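\documentclass[12pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[margin=2.4cm]{geometry}
\usepackage[colorlinks=true]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\allowdisplaybreaks
\newcommand{\e}{\varepsilon}
\newcommand{\la}{\lambda}
\newcommand{\R}{\mathrm R}
\newcommand{\w}{\mathfrak w}
\newcommand{\Lop}{\mathscr L}
\newcommand{\Nop}{\mathscr N}
\newcommand{\I}{\mathrm I}
\newcommand{\II}{\mathrm{II}}
\newcommand{\hi}{\mathrm{hi}}
\newcommand{\lo}{\mathrm{lo}}
\newcommand{\jb}[1]{\langle #1\rangle}
\newcommand{\dd}{\,\mathrm d}

\title{\bf Self-sustained steady states of Rayleigh-stable Couette flow
with Coriolis force}
\author{Claude}
\date{Autonomous unpublished manuscript}

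\begin{document}
\maketitle

\begin{abstract}
Couette flow with Coriolis coefficient $f$ is inertially unstable for
$f\in(0,1)$. We consider the Rayleigh-stable range $f\notin[0,1]$, which
contains the Keplerian value $f=4/3$. For every such $f$ we prove that the
unforced Navier--Stokes equations have non-laminar steady solutions. In
$\mathbb R^3$ they are horizontally periodic, and their velocity gradient is
arbitrarily close to that of Couette flow. Between no-slip plates they exist
at every sufficiently large Reynolds number and carry more momentum than the
laminar flow. Rayleigh's criterion therefore does not imply global stability
at any of these rotation rates. The solutions are sustained by a cycle
between a long two-dimensional wave, a pair of oblique subharmonic waves and
a Stewartson layer.
\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{Presentation of the problem}

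Rayleigh's criterion decides whether an infinitesimal exchange of fluid
across a rotating shear flow releases energy. It is an old question whether a
flow that passes this test can still sustain a non-laminar motion of finite
amplitude. The question is best known from accretion disks, whose Keplerian
rotation is Rayleigh-stable and which must nevertheless transport angular
momentum \cite{BHS,LL,ROC}.

The local model is the Navier--Stokes system with Coriolis force,
\begin{equation}
\partial_tV+V\cdot\nabla V+fe_3\times V=\nu\Delta V-\nabla P,
\qquad \operatorname{div}V=0 .
\end{equation}
The Couette flow $V=(y,0,0)$ is a solution, with Rayleigh discriminant
\[
\R=f(f-1).
\]
Keplerian shear corresponds to $f=4/3$. The perturbation $u=V-(y,0,0)$ obeys
\begin{equation}\label{eq:pert}
\partial_tu+u\cdot\nabla u+y\partial_xu+\big((1-f)u_2,\,fu_1,\,0\big)
=\nu\Delta u-\nabla q,\qquad \operatorname{div}u=0 .
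\end{equation}
Fan, Han and Wang \cite{FHW} proved nonlinear instability in $\mathbb R^3$
when $\R<0$. We treat the case $\R>0$. A bar denotes the average in $x$ and
$z$.

\begin{definition}
A \emph{non-laminar steady state} is a smooth time-independent solution
$(u,q)$ of \eqref{eq:pert}, periodic in $x$ and $z$, such that
\[
0<\mathcal D(u):=\int\overline{|\nabla u|^2}\dd y<\infty .
\]
\end{definition}

\subsection{Roadmap and main results}

\begin{theorem}\label{thm:space}
Let $f\notin[0,1]$, $\nu>0$ and $\delta>0$. Then \eqref{eq:pert} has a
bounded non-laminar steady state in $\mathbb R^3$ with
$\|\nabla u\|_{L^\infty}\le\delta$. The field $u-\bar u$ is square integrable
over a period cell, and
\[
-\int\overline{u_1u_2}\dd y=\nu\mathcal D(u)>0 .
\]
\end{theorem}

These solutions need no boundary. They persist when distant walls are added.

\begin{theorem}\label{thm:channel}
Let $f\notin[0,1]$. There are $\nu_0,L_1,L_3,C>0$ such that, for every
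$0<\nu<\nu_0$, the system \eqref{eq:pert} in $|y|<1$ with $u|_{y=\pm1}=0$ has
a non-laminar steady state with periods $L_1\sqrt\nu$ and $L_3\sqrt\nu$. It
satisfies
\[
\int_{-1}^1\overline{|u|^2}\dd y\le C\nu,\qquad
C^{-1}\sqrt\nu\le\mathcal D(u)\le C\sqrt\nu .
\]
Its mean wall stress is $\nu(1+\frac12\mathcal D(u))$, which exceeds the
laminar value $\nu$. In particular Couette flow is not globally attracting.
\end{theorem}

\begin{remark}
We make no claim about the stability of these states or about turbulence. The
Reynolds numbers produced by the proof are extremely large. The marginal
cases $f=0$ and $f=1$ are not covered.
\end{remark}

The construction uses waves that are very long in $x$ and longer still in
$z$. After Fourier transformation the steady equation is an ODE in the
frequency $\eta$ dual to $y$. A long wave is strongly amplified when it
crosses $\eta=0$, by the Orr mechanism \cite{Orr}. Three interactions close a
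cycle.
\begin{enumerate}
\item A nearly two-dimensional wave drives two oblique waves of twice its
streamwise wavelength.
\item The Reynolds stress of the oblique waves drives an $x$-independent
flow. This flow spreads over a Stewartson layer \cite{Stew}, which is much
thicker than the critical layer.
\item That flow scatters the first wave back to frequencies from which it is
amplified again.
\end{enumerate}
Let $A_n(z)$ be the amplitude of the $n$-th streamwise harmonic and
$D=-i\partial_z$. In the limit we obtain
\begin{equation}\label{eq:amp}
n\Lambda^{D^2/n^2}A_n+c_1\big(|D|^{5/3}A_1^2\big)A_n
=\delta_{n1}\,c_2\big(2A_2A_1''+A_2'A_1'\big),\qquad n\ge1,
\end{equation}
where $c_1=\frac{\pi^2}6(1-f)^2\R^{-1/6}$, $c_2=\frac\pi2(1-f)^2$, and
$\Lambda>1$ is a free parameter. The sign $\R>0$ is used twice. It creates the
Stewartson layer, and it weakens the amplification of oblique waves by the
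factor $\Lambda^{-D^2/n^2}$. We show that \eqref{eq:amp} has a nondegenerate
nonzero solution.

Two difficulties arise in the passage from \eqref{eq:amp} to \eqref{eq:pert}.
First, every harmonic is amplified, so the nonlinear term is not small in an
ordinary norm. We use the direction of propagation in $\eta$: the
amplification is reached only through an interaction with an $x$-independent
flow or with a harmonic of the opposite sign. Second, for large spanwise
frequency the transport term loses a derivative that viscosity cannot restore
uniformly. There we use the dispersion of inertial waves.

\subsection{Literature review}

For $\R>0$, stability under perturbations smaller than a power of $\nu$ is
proved in \cite{CDW,HSX,LSWWZ}. Those results do not address larger
perturbations. Simulations \cite{BHS,LL} and experiments \cite{Ji} have found
no effective hydrodynamic transport in the Keplerian regime at accessible
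Reynolds numbers.

Without rotation, steady states were computed by Nagata \cite{Nagata} and
explained by the self-sustaining process \cite{Waleffe} and by vortex--wave
interaction \cite{HS}. Deguchi \cite{Deguchi} computed such states at the
scale $\sqrt\nu$ in unbounded Couette flow. The closest earlier work is that
of Rincon, Ogilvie and Cossu \cite{ROC}. They continued steady states
numerically into the cyclonic range $f<0$, and found that their methods fail
in the anticyclonic range $f>1$, including the Keplerian case. We know of no
earlier proof or computation of steady states for $f>1$ in $\mathbb R^3$ or
between no-slip plates.

\begin{table}[htbp]
\centering
\caption{Couette flow with Coriolis force}
\begin{tabular}{c|c|c}
\hline
References & range of $f$ & conclusion\\ \hline
\cite{FHW} & $(0,1)$ & nonlinear instability\\
\cite{CDW,HSX,LSWWZ} & within $\R>0$ & stability for small data\\
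\cite{ROC} & part of $f<0$ & steady states (numerical)\\
This paper & all $f\notin[0,1]$ & steady states (proved)\\ \hline
\end{tabular}
\end{table}

Several ingredients come from earlier work. The treatment of the stationary
problem as an ODE in $\eta$ follows \cite{FHW}. The first interaction is a
long-wave form of Craik's resonant triad \cite{Craik,GL}. The enhanced mean
flow generated by two oblique waves appears in the formal theory \cite{WLC}.
The sensitivity of long waves to weak defects of Couette flow is described in
\cite{LK}.

\subsection{Organization of the paper}

Section~\ref{sec:pre} fixes the scaling and the norms.
Section~\ref{sec:lin} studies the linear problem. Section~\ref{sec:non}
estimates the nonlinear term and derives \eqref{eq:amp}, which is solved in
Section~\ref{sec:amp}. Section~\ref{sec:proof} proves the two theorems. An
elementary ODE lemma is placed in the appendix.

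\section{Preliminary}\label{sec:pre}

\subsection{Scaling and Fourier variables}

Fix $f$ with $\R>0$, and let $\Lambda>1$ be given by
Proposition~\ref{prop:amp}. Put $\gamma=\log\Lambda/(2\R)$. For small $\e>0$
define
\[
\la=e^{-\gamma/\e^2},\qquad G=\e^2/\la,\qquad \ell=\e^{-1/3},\qquad M=\e^{-2}.
\]
Constants $c,C>0$ depend only on $f$ and $\Lambda$ and may change from line
to line. A quantity is \emph{negligible} if it is $O(\la^c)$. It stays
negligible after multiplication by any power of $1/\e$.

We take $\nu=\la$ and write
\[
u=\sum_{n,k\in\mathbb Z}\int\hat u(n,k,\eta)\,e^{i(\la nx+\eta y+\e\la kz)}\dd\eta,
\qquad v=v[u]=u_2/\la .
\]
All fields are real and divergence free. They are invariant under the
reflection $z\mapsto-z$, under the rotation $(x,y)\mapsto(-x,-y)$, and under
the simultaneous shift of $x$ and $z$ by half a period. Equation
\eqref{eq:pert} respects these symmetries. They force $n\equiv k\pmod2$, and
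$\hat v$ is imaginary and even in $k$. We call $|n|$ the \emph{level} of a
mode. Definitions given for $n>0$ extend to $n<0$ through
$(n,k,\eta)\mapsto-(n,k,\eta)$.

For $(n,k)\ne(0,0)$ set
\[
\xi=(\la n,\eta,\e\la k),\quad \rho=(n^2+\e^2k^2)^{1/2},\quad\kappa=\la\rho,
\quad\theta=\e k/\rho,\quad\Omega=\e k/|\xi| .
\]
Write $\hat u=me_m+te_t$ in the orthonormal frame
\[
e_t=\rho^{-1}(\e k,0,-n),\qquad
e_m=|\xi|^{-1}\big(\eta\rho^{-1}(n,0,\e k)-\kappa e_2\big).
\]
Then
\begin{equation}\label{eq:comp}
\hat u_1=\frac{n\eta}{\rho|\xi|}m+\theta t,\qquad
\hat v=-\frac{\rho m}{|\xi|},\qquad
\hat u_3=\frac{\theta\eta}{|\xi|}m-\frac n\rho t .
\end{equation}
Divide the steady equation by $\la$ and project it on the frame. It becomes
$\Lop u=\Nop(u,u)$, where $\Nop(u,w)=-\la^{-1}u\cdot\nabla w$ and $\Lop u=F$
means
\begin{equation}\label{eq:L}
\begin{aligned}
(-n\partial_\eta+|\xi|^2)m-n\eta|\xi|^{-2}m-f\Omega t&=F_m,\\
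(-n\partial_\eta+|\xi|^2)t-(1-f)\Omega m&=F_t .
\end{aligned}
\end{equation}
For $n=0$ this system is algebraic, with determinant $|\xi|^4+\R\Omega^2$.
Hence
\begin{equation}\label{eq:mean}
|\hat u|\lesssim\frac{|\hat F|}{|\xi|^2+|\Omega|},\qquad
\hat u_1=\frac{|\xi|^4\hat F_1+(1-f)\e k\eta\hat F_3}{|\xi|^6+\R\e^2k^2}
\quad\text{if }F_2=0 .
\end{equation}
The mode $(0,0)$ has the form $\big(\int_0^yg\dd y',0,0\big)$ with $g$ even.
On this mode we define $\Lop^{-1}\Nop(u,w)$ by $g=\overline{v[u]w_1}$. A
solution of
\begin{equation}\label{eq:fixed}
u=\mathscr T(u,u),\qquad\mathscr T=\Lop^{-1}\Nop,
\end{equation}
is then a steady solution of \eqref{eq:pert}.

\subsection{Weights}

Let $\Pi=\max(|n|,1)+|\xi|^2$ and
\[
\w=\jb{n,k,\eta}^{12}e^{|2n+\eta|}\varpi(k),\qquad
\varpi(k)=\min\big(e^{20\gamma|k|},\la^{-10}\big).
\]
If a frequency is the sum of two frequencies, labelled $1$ and $2$, then
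\begin{equation}\label{eq:tame}
\w\lesssim\w_1\w_2\min\big(\jb{n_1,k_1,\eta_1},\jb{n_2,k_2,\eta_2}\big)^{-12}.
\end{equation}
For $n>0$, $\eta\le\eta'$ and each fixed $p$ we have
\begin{equation}\label{eq:kernel}
\jb{\eta-\eta'}^p\,\frac{\w(\eta)}{\w(\eta')}\,
e^{-\frac1n\int_\eta^{\eta'}|\xi|^2}
\lesssim e^{-\frac cn\int_\eta^{\eta'}\Pi}\le e^{-c(\eta'-\eta)} .
\end{equation}
Indeed, $|2n+\eta|$ decreases at unit rate as $\eta$ decreases to $-2n$, and
beyond that point $|\xi|^2\ge4n$.

With $\varsigma(x)=\min(x,1/x)^{1/4}$ define
\[
h(\eta)=\frac{\eta^{3/2}}{\varsigma(\eta)+\varsigma(\ell\eta)}\quad(0<\eta\le1),
\]
and put $h=0$ for $\eta\le0$ and $h=h(1)$ for $\eta\ge1$. On $(0,1)$ we have
$\frac54\le\eta h'/h\le\frac74$ and $\frac12\eta^{3/2}\le h\le\eta^{5/4}$.
Moreover
\begin{equation}\label{eq:h}
h(\eta_1+\eta_2)\lesssim h(\eta_1)+h(\eta_2),\qquad
\|\eta/h\|_{L^2(0,\eta_*)}\lesssim\min(1,\ell\eta_*)^{1/4}\quad(\eta_*\le1).
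\end{equation}
The sizes assigned to the levels are
\[
r=\ell^{1/4}G^{-1/2},\qquad s_1=(G\ell)^{-1/2},\qquad
s_n=\ell^{-1/2}r^n\quad(n\ge2).
\]
Thus $G\ell s_1^2=Gs_2=1$. For $n>0$ put
\[
a=\e+|\theta|,\qquad\omega=1+Gh,\qquad\omega^*=\tau_n^{-1}+Gh,
\]
where $\tau_1=\la^{1/8}$ and $\tau_n=\ell^{-1/4}$ for $n\ge2$.

\subsection{The function space}

We use two overlapping sets of modes,
\[
\I=\{|k|\le M(|n|+6)\},\qquad\II=\{|k|\ge M\max(|n|,1)\}.
\]
Unless indicated otherwise, $\|\cdot\|_p$ is the $L^p$ norm in $\eta$. For
$(n,k)\in\I$ with $n>0$ define
\begin{align*}
[F]&=\e^{-1}\|\omega^*\w\,(F_t,F_m/a)\|_2,\\
|u|_\omega&=\e^{-1}\|\omega\Pi\w\,(\hat u_1/a,\hat u_2/a,\hat u_3)\|_2
+\|\omega\w\hat v\|_1 .
\end{align*}
Let $|u|_\circ$ be the last expression with $\omega$ replaced by $1$.

For $n=0$ and $|k|\le6M$, let $\|u\|_{0,k}$ be the infimum of the numbers $C_0$
for which the mode is the sum of a \emph{principal} and a \emph{residual} part
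with the following bounds. Put $\vartheta=\min(|\eta|,1)+\ell^{-1}$. If
$k\ne0$, the principal part satisfies
\begin{equation}\label{eq:princ}
\begin{gathered}
\jb{k,\eta}^6\w\Big(\frac{\vartheta^4|\hat u_1|}{\e^2}
+\frac{\vartheta^2|\hat v|}{\e^2}+\frac{\vartheta|\hat u_3|}{\e}\Big)\le C_0s_1^2,\\
\|\jb{k,\eta}^6\w\,\partial_\eta\hat u\|_1\le C_0\la^{3/4},
\end{gathered}
\end{equation}
and the residual part satisfies
$\|\jb\eta\w\hat u\|_2+\|\w\hat v\|_1\le C_0\la^{21/20}$. If $k=0$, the
principal part satisfies $\jb\eta^6\w|\hat g|\le C_0\e^2s_1^2$ and
$\|\jb\eta^6\w\partial_\eta\hat g\|_1\le C_0\la^{3/4}$, the residual part
satisfies $\|\w\hat g\|_2\le C_0\la^{21/20}$, and we also require
$\|g\|_{L^1(\dd y)}\le C_0\la^{1/4}$. The $L^1$ norm of a derivative always
means total variation.

For $(n,k)\in\II$ define
\[
\|u\|_{\II}=\e\|\Pi\w\hat u\|_2
+\kappa^{1/2}\big\|\Pi\w\hat u/|\xi|\big\|_{L^1(|\xi|\le1)} .
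\]
The Banach space $X$ is given by the norm
\[
\|u\|_X=\sum_{(n,k)\in\I,\ n>0}s_n^{-1}[\Lop u]+\sum_{|k|\le6M}\|u\|_{0,k}
+\sum_{(n,k)\in\II}r^{-|k|/M}\|u\|_\II .
\]

\section{The linear analysis}\label{sec:lin}

\subsection{Kelvin modes}

Let $n>0$, $b=\e k/n$, $J=\R b^2$ and $j=\frac12\min(J,1)$. Without force and
viscosity, \eqref{eq:L} reads
\begin{equation}\label{eq:inv}
\partial_\eta p=-fbt,\qquad\partial_\eta t=-(1-f)b\,p/|\xi|^2,\qquad p=|\xi|m .
\end{equation}
Viscosity contributes only a scalar factor. Thus $\Lop^{-1}F$ at $\eta$ is
obtained by solving \eqref{eq:inv} with data $(F_m,F_t)$ at $\eta'\ge\eta$,
multiplying by $n^{-1}\exp(-n^{-1}\int_\eta^{\eta'}|\xi|^2)$, and integrating
in $\eta'$. This is the only square integrable solution. A prime on $\xi$, $m$
or $t$ denotes the value at $\eta'$.

\begin{lemma}\label{lem:kelvin}
Let $(m,t)$ solve \eqref{eq:inv}. Put $S=|t'|+|m'|/a$ and
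$\Theta=aS|\xi'|(\kappa/|\xi'|)^j$.
\begin{enumerate}
\item[\rm(a)] If $\eta\le\eta'\le0$, then $|t|+|m|/a\lesssim S$.
\item[\rm(b)] If $0\le\eta\le\eta'$, then
$|m|\lesssim\Theta\kappa^{-j}|\xi|^{j-1}$ and
$|t|\lesssim S+a\Theta\kappa^{-j}|\xi|^{j-1}$.
\item[\rm(c)] If $\eta\le0\le\eta'$, then $|t|\lesssim S+a\Theta/\kappa$ and
$|m|\lesssim\Theta/|\xi|+a(S+a\Theta/\kappa)$.
\item[\rm(d)] If $J\ge1$ and $\eta\le\eta'$, then
$|m|+|t|\lesssim(|\xi'|/|\xi|)^{1/2}(|m'|+|t'|)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $\eta=-\kappa\sinh s$, so that $e^{|s|}\simeq|\xi|/\kappa$. Then
$p_s=fb|\xi|t$ and $t_s=(1-f)bm$. The equation
\begin{equation}\label{eq:osc}
x_{ss}+|\tanh s|\,x_s+Jx=0
\end{equation}
is satisfied by $x=p$ for $s\le0$ and by $x=t$ for $s\ge0$. Since
$|\theta|\simeq\min(|b|,1)$, Lemma~\ref{lem:osc}(i) gives
\begin{align*}
|p|+|\theta||\xi||t|&\lesssim(|\xi|/|\xi'|)^j\,|\xi'|\,(|m'|+|\theta||t'|),
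&&0\le\eta\le\eta',\\
|t|+|\theta||m|&\lesssim(|\xi'|/|\xi|)^j\,(|t'|+|\theta||m'|),
&&\eta\le\eta'\le0 .
\end{align*}
These two bounds give (d), and give (a)--(c) when $|b|\ge1$. When $|b|\le1$,
insert the first bound in the equation for $t$ on $\eta\ge0$, using
$j\le\frac12$. Insert the second in the equation for $p$ on $\eta\le0$. For
(c), compose at $\eta=0$.
\end{proof}

\subsection{Moderate slopes}

Write $\Xi=n^{-1}e^{-ck^2/n^2}+\la^c$. In $\I$ we have $|k/n|\le7M$. Hence
powers of $\jb{k/n}$ are absorbed in $\Xi$ by decreasing $c$, and
$\e\rho\lesssim n$.

\begin{lemma}\label{lem:I}
Let $(n,k)\in\I$, $n>0$, $[F]\le1$ and $u=\Lop^{-1}F$.
\begin{enumerate}
\item[\rm(i)] $|u|_\omega\lesssim1$ and $|u|_\circ\lesssim\tau_n+\Xi$.
\item[\rm(ii)] $\|\w\hat u\|_\infty\lesssim1$, and
$\|\jb{n,k,\eta}^{-5}\w\,(\partial_\eta\hat u_3,\partial_\eta(\eta\hat u))\|_1
\lesssim\e$.
\item[\rm(iii)] Let $n=1$. Take the response to $F1_{\eta>0}$. Restrict its
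horizontal components to $\eta\le-\la^{1/4}$ and its component $\hat v$ to
$\eta\le\la^{1/4}$, and call the results $u_1^\flat,u_3^\flat,v^\flat$. For
each $p$,
\[
\|\jb{k,\eta}^p\w\,(\hat u_1^\flat/\e^2,\hat u_3^\flat/\e)\|_\infty
+\|\jb{k,\eta}^p\w\hat v^\flat\|_1\lesssim_p\Xi ,
\]
and $\hat u_1^\flat,\hat u_3^\flat$ have total variation $O(\e^{-C})$ with the
same weight. The remainders $u_1-u_1^\flat$, $u_2$, $u_3-u_3^\flat$ and
$v-v^\flat$ contribute $O(\la^{1/9})$ to $|u|_\circ$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\sigma=\e^{-1}\omega^*\w(|F_t|+|F_m|/a)$, so that $\|\sigma\|_2\lesssim1$.
We use Lemma~\ref{lem:kelvin} and \eqref{eq:kernel} throughout.

\smallskip\noindent\textbf{Step 1 (regular contributions).}
We call regular the terms of Lemma~\ref{lem:kelvin} that do not contain
$\Theta$, and all terms if $\kappa\ge1$ or $\eta\ge1$. They satisfy
$|t|+|m|/a\lesssim\jb{\eta-\eta'}S$. The kernel
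$n^{-1}\Pi(\eta)\exp(-\frac cn\int_\eta^{\eta'}\Pi)$ passes Schur's test, and
$\omega(\eta)\le\omega^*(\eta')$. This bounds the $L^2$ part of $|u|_\omega$.

For $\hat v=-\rho m/|\xi|$ we use $\e\rho\lesssim n$. On $|\xi|\ge1$ apply the
Cauchy--Schwarz inequality. On $|\xi|\le1$, a source at $\eta'\le0$ produces
the factor $\log(2/|\eta'|)$, which is square integrable near $0$. A source at
$\eta'>0$ produces the factor $\log(1/\la)$, which is harmless because
\begin{equation}\label{eq:inverseweight}
\|e^{-c\eta}/\omega^*\|_{L^2(0,\infty)}\lesssim G^{-1/3}.
\end{equation}
Since $\omega^*\ge\tau_n^{-1}$, the regular contributions to $|u|_\circ$ are
$O(\tau_n)$.

\smallskip\noindent\textbf{Step 2 (the amplified contribution).}
Let $\kappa\le1$ and $\eta\le1$. Define
\[
\bar\Theta=\frac{\e a}n\int_0^\infty\sigma\,|\xi'|
\Big(\frac\kappa{|\xi'|}\Big)^j\frac{e^{-c\eta'}}{\omega^*}\dd\eta' .
\]
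We claim that $\bar\Theta/\la\lesssim\Xi$. Use $|\xi'|\le\eta'+\kappa$. The
term $\kappa$ is negligible by \eqref{eq:inverseweight}. By \eqref{eq:h} and
$a\lesssim\e\jb{k/n}$, the term $\eta'$ contributes at most $C\jb{k/n}/n$. This
is negligible if $\kappa\ge\la^{1/2}$, since then $n\gtrsim\e\la^{-1/2}$. The
part $\eta'\le\la^{1/4}$ is negligible by \eqref{eq:h}. In the remaining case
$(\kappa/|\xi'|)^j\le\la^{j/4}\le e^{-ck^2/n^2}+\la^{1/8}$. This proves the
claim.

With $E=\exp(-\frac cn\int_{\min(\eta,0)}^0\Pi)$, the terms containing $\Theta$
satisfy
\[
\w|t|\lesssim\frac{a\bar\Theta}\kappa E,\qquad
\w|m|\lesssim\bar\Theta\Big(\kappa^{-j}|\xi|^{j-1}+\frac{a^2}\kappa\Big)E .
\]
Here $\|\Pi E\|_{L^2(\eta\le1)}\lesssim n$. The term $\kappa^{-j}|\xi|^{j-1}$
contributes $O(\e^{-3}\kappa^{1/2}\Xi)$ to the $L^2$ part of $|u|_\circ$, which
is negligible. The other terms contribute $O(\jb{k/n}\Xi)$. Also
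\[
\|\w\hat v\|_1\lesssim\frac{\bar\Theta}\la\big(1+a^2\log(1/\la)\big)
\lesssim\jb{k/n}^2\,\Xi .
\]
This proves the bound for $|u|_\circ$.

It remains to treat the weight $Gh$ on $0\le\eta\le1$. There we use
$|\xi'|/|\xi|\le\eta'/\eta$, and $h(\eta)/h(\eta')\le(\eta/\eta')^{5/4}$ for
$\eta'\le1$. We obtain $Gh\,\w(|t|+|m|/a)\lesssim(\e/n)\eta^{1/4}$, and hence
$Gh\,\w|\hat v|\lesssim\eta^{-3/4}$. This proves (i).

\smallskip\noindent\textbf{Step 3 (pointwise bounds).}
The same estimates give $\|\w t\|_\infty\lesssim\e$ and
$\|\w m\|_\infty\lesssim1$. By \eqref{eq:comp} and \eqref{eq:L},
\begin{align*}
|\partial_\eta\hat u_3|&\lesssim|F_m|+|F_t|+|\xi|^2|\hat u|+\e|k||\hat v|
+\e^2k^2|t|/|\xi|,\\
|\partial_\eta(\eta\hat u)|&\lesssim\jb k|\hat u|
+|\eta|\big(|F_m|+|F_t|+|\xi|^2|\hat u|\big).
\end{align*}
Since $\e^2\int_{|\eta|\le1}|\xi|^{-1}\dd\eta\lesssim1$, part (ii) follows.

For $n=1$, the response to $F1_{\eta>0}$ decays like $e^{-c|\eta|^3}$ on
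$\eta<0$. Step 2 and \eqref{eq:L} therefore give the bounds for the parts
marked $\flat$. The response to $F1_{\eta\le0}$ is $O(\tau_1)$. On
$\eta\ge\la^{1/4}$ we have $\omega\gtrsim\la^{-1/2}$. On $|\eta|\le\la^{1/4}$
the supremum bound gives $\|\hat u\|_2\lesssim\la^{1/8}$. On
$\eta\le-\la^{1/4}$ the component $\hat u_2$ carries the factor
$\kappa/|\xi|\lesssim\e^{-C}\la^{3/4}$. This proves (iii).
\end{proof}

The next lemma shows that a fixed mode is described by one number, the mass of
$\hat v$ near $\eta=0$.

\begin{lemma}\label{lem:fixed}
Fix $(n,k)$ with $n>0$, and put $\eta_0=\e^{10}$. Let $[F]\le1$,
$u=\Lop^{-1}F$ and $\phi=\int_{|\eta|\le\eta_0}\hat v\dd\eta$. As $\e\to0$,
uniformly in $F$,
\begin{equation}\label{eq:gain}
\phi=-\frac\pi{\la n}\Lambda^{-k^2/n^2}\int_0^\infty\eta\,e^{-\eta^3/3n}
(F_m+fbF_t)\dd\eta+o(1).
\end{equation}
Moreover $\int_{|\eta|>\eta_0}\w|\hat v|=o(1)$, and
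\begin{equation}\label{eq:profile}
\hat u=(1-f)\frac bn\,\phi\,e^{\eta^3/3n}\,1_{\eta<0}\,\big(-(1-f)b,\,0,\,1\big)
\end{equation}
up to an error which is $o(1)$ in the $L^2$ part of $|\cdot|_\circ$. If $n=1$,
then \eqref{eq:profile} holds for $\hat u_3^\flat$ up to $o(\e)$, uniformly on
$\eta\le-\e^5$.
\end{lemma}

\begin{proof}
Here $a\simeq\e$, $J=O(\e^2)$ and $\la^{2J}=\Lambda^{-k^2/n^2}$. By the
preceding proof, the regular contributions and the sources at $\eta'<\e^5$ are
$o(1)$, and large $\eta'$ contribute uniformly little. So let
$\e^5\le\eta'\le C$.

Lemma~\ref{lem:kelvin}(b) and \eqref{eq:inv} give
\[
p(\eta_0)=Q+o(\e S\eta'),\qquad b\eta_0t(\eta_0)=o(\e S\eta'),\qquad
Q=\eta'(m'+fbt').
\]
By Lemma~\ref{lem:kelvin} and Step 2 above, such errors contribute $o(1)$. We
may therefore take $(p,t)=(Q,0)$ at $\eta_0$.

If $k=0$, then $p=Q$ and $\phi=-(\pi+o(1))Q/\la$. Let $k\ne0$. The points
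$\pm\eta_0$ correspond to $|s|=\log(1/\la)+O(\log(1/\e))$.
Lemma~\ref{lem:osc}(ii) gives $p=Q\la^Je^{-Js}(1+o(1))$ for $s\le0$. By
\eqref{eq:inv} this formula persists for $0\le s\le L$, for any fixed $L$.
Integrating the equation for $t$, we find at $s=L$
\[
t=(1-f)\frac b\kappa Q\la^J\big(\pi+O(e^{-L})+o(1)\big),\qquad t_s=O(e^{-L})t .
\]
Apply Lemma~\ref{lem:osc}(ii) to $t$ on $s\ge L$, and then let $L\to\infty$.
This yields
\[
t(-\eta_0)=(\pi+o(1))(1-f)\,bQ\la^{2J}/\kappa .
\]
On the other hand, \eqref{eq:inv} and \eqref{eq:comp} give
$t(-\eta_0)=-(1-f)b\phi/\rho$. Hence $\phi=-(\pi+o(1))Q\la^{2J-1}$.
Superposition in $\eta'$, with the viscous factor, proves \eqref{eq:gain}.

For $-C\le\eta\le-\eta_0$ we have $|m|\lesssim\e|t|$, up to negligible terms.
So $t$ changes there by a relative amount $O(\e^2\log(1/\e))$, and the mass of
$\hat v$ there is of the same order. For $\eta\le-\e^5$, integration of the
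equation for $p$ gives $m=(f+o(1))bt$. Now \eqref{eq:profile} follows from
\eqref{eq:comp}. The region $\eta>\eta_0$ is negligible because of the weight
$\omega$.
\end{proof}

\subsection{Large slopes}

\begin{lemma}\label{lem:II}
For $(n,k)\in\II$,
\begin{align}
\|\Lop^{-1}F\|_\II&\lesssim\|\w\hat F\|_2,\label{eq:plain}\\
\|\Lop^{-1}F\|_\II&\lesssim\frac1{\e|k|}\Big(\|\Pi\jb\xi\w\hat F\|_2
+\|\Pi\jb\xi\w\,\partial_\eta\hat F\|_{L^1+L^2}\Big).\label{eq:disp}
\end{align}
If $\hat F$ vanishes for $|\xi|\le\la^{-1/8}$, both bounds hold with an
additional factor $\e$.
\end{lemma}

\begin{proof}
For $n=0$ use \eqref{eq:mean} and $\Pi\lesssim|\xi|^2+|\Omega|$. Let $n>0$.
Then $J\ge1$, so Lemma~\ref{lem:kelvin}(d) applies. On $|\xi|\ge1$, Schur's test
gives $\|\Pi\w\hat u\|_2\lesssim\|\w\hat F\|_2$. On $|\xi|\le1$,
\[
\Pi\w|\hat u|\lesssim|\xi|^{-1/2}\int e^{-c|\eta'|}\w|\hat F|\dd\eta' .
\]
On this set $\||\xi|^{-1/2}\|_2\lesssim1/\e$ and
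$\||\xi|^{-3/2}\|_1\lesssim\kappa^{-1/2}$. This proves \eqref{eq:plain}. Under
the support condition the last integral is negligible, which gives the factor
$\e$. The same kernel bounds hold for a force $nF$, with right side
$\|\Pi\w\hat F\|_{L^1+L^2}$.

Write \eqref{eq:L} as $(\mathscr L'+\mathscr A)(m,t)=(F_m,F_t)$, where
$\mathscr A$ consists of the two terms containing $\Omega$. Then
\[
\Lop^{-1}F=\mathscr A^{-1}F-\Lop^{-1}\mathscr L'\mathscr A^{-1}F .
\]
We have $|\mathscr A^{-1}|\lesssim|\xi|/(\e|k|)$ and
$|\partial_\eta e_m|\le1/|\xi|$. Therefore
\[
|\mathscr L'\mathscr A^{-1}F|\lesssim(\e|k|)^{-1}\jb\xi
\big(\Pi|\hat F|+n|\partial_\eta\hat F|\big),
\]
and \eqref{eq:disp} follows.
\end{proof}

\section{The nonlinear estimates}\label{sec:non}

\subsection{The leading interactions}

We single out three parts of $\mathscr T$. In each of them the inputs and the
output are restricted to $\I$.
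\begin{itemize}
\item $B_0$ consists of the interactions of $n=1$ with $n=-1$.
\item $B_1(u,w)$ is the response to $-v[u]\,\partial_yw_1\,e_1$, where $u$ has
$n\ne0$, and $w$ has $n=0$ and $k\ne0$.
\item $B_2$ consists of the interactions of $n=\pm2$ with $n=\mp1$.
\end{itemize}

\begin{proposition}\label{prop:bil}
The bilinear maps $B_0,B_1,B_2$ are bounded on $X$, uniformly in $\e$. The norm
of $\mathscr T-B_0-B_1-B_2$ tends to zero as $\e\to0$.
\end{proposition}

\begin{proof}
The norm of $X$ is a sum over modes. It thus suffices to treat $F=\Nop(u,w)$
for two modes of unit norm, with frequencies labelled $1$ and $2$. We have
\[
\hat F=-i\big(\hat u_1*n_2\hat w+\hat v*\eta_2\hat w+\hat u_3*\e k_2\hat w\big).
\]

\smallskip\noindent\textbf{Step 1 (three product estimates).}
By \eqref{eq:tame} and Young's inequality,
\begin{equation}\label{eq:crude}
\|\w\hat F\|_2\lesssim\la^{-1}\|\w\hat u\|_2\|\jb\xi\w\hat w\|_2 .
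\end{equation}
If both factors lie in $\I$ and $n_1,n_2,n_1+n_2\ne0$, then
\begin{equation}\label{eq:prod}
\e^{-1}\|\w(\hat F_1/a,\hat F_2/a,\hat F_3)\|_2\lesssim|u|_\circ|w|_\circ .
\end{equation}
Indeed $|n_2|+|\eta_2|+\e^2|k_2|\lesssim\Pi_2$. Since
$a\simeq\min(1,\e\jb{k/n})$, the ratio $a_2/a$ is bounded by the square of the
minimum in \eqref{eq:tame}. Place $\hat v$ in $L^1$. In the other two terms,
place the factor of lower frequency in $L^1$, using the spare powers in
\eqref{eq:tame}. This proves \eqref{eq:prod}. With a loss $\e^{-C}$, the same
argument bounds $\|\w\hat F\|_2$ when some of the levels vanish.

The exception is a first factor $u=(U(y),0,0)$ with $U'=g$. Split $g$ by a
smooth even cutoff at $|\eta|\simeq\la$. The low part of $U$ is bounded by
$C\la^{1/4}$ and has spectrum in $|\eta|\le2\la$. By a partition into intervals
of length $\la$, it multiplies $L^2(\w^2)$ and $L^2(\omega^2\w^2)$ with norm
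$O(\la^{1/4})$. Since $\|\w\hat g\|_2\lesssim\e^2s_1^2$, the high part satisfies
\begin{equation}\label{eq:U}
\|\w\hat U\|_1\lesssim\la^{1/2},\qquad
G\|h(|\eta|)\w\hat U\|_1\lesssim\e^2/\ell .
\end{equation}

\smallskip\noindent\textbf{Step 2 (outputs in $\I$ with $n>0$).}
A factor outside $\I$, at level $p$, has
$\|\Pi\w\hat u\|_2\lesssim\e^{-1}r^{p+6}$. Its contribution is negligible by
\eqref{eq:crude} and \eqref{eq:U}, since $G\la^{-1}r^6$ is negligible. Assume
from now on that both factors lie in $\I$. Recall that
$|u|_\omega\lesssim s_{|n_1|}$ if $n_1\ne0$, by Lemma~\ref{lem:I}.

Suppose $n_1,n_2>0$. By \eqref{eq:h},
$\omega^*(\eta)\lesssim\tau_n^{-1}(\omega(\eta_1)+\omega(\eta_2))$. So
\eqref{eq:prod}, with the weight $\omega$ on one factor, gives
\[
[F]\lesssim\ell^{1/4}s_{n_1}s_{n_2}\le\ell^{-1/4}s_n .
\]

Suppose the two modes have indices $-p<0$ and $n+p$. We use $\omega^*\lesssim G$
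and obtain $[F]\lesssim G|u|_\circ|w|_\circ\lesssim Gs_ps_{n+p}$. The ratio
$Gs_ps_{n+p}/s_n$ is negligible if $p\ge2$. It equals $\ell^{-1/4}$ if $p=1$
and $n\ge2$. It equals $1$ if $p=n=1$, which is the case of $B_2$.

Suppose one factor is $x$-independent. Its residual part is negligible, because
$G\la^{21/20}$ is. The transport by the mode $(0,0)$ is $o(1)$ by Step 1. For
the principal part use
\[
\omega^*(\eta)\lesssim\tau_n^{-1}\omega(\eta_{\rm wave})+Gh(|\eta_{\rm mean}|).
\]
The first term gives a negligible contribution. In the second, the wave enters
only through $|\cdot|_\circ$, and $Gs_1^2=1/\ell$. By \eqref{eq:princ}, the term
$B_1$ is bounded, relative to $s_n$, by
\begin{equation}\label{eq:B1}
\ell^{-1}\|h(|\eta|)\,\eta\,\vartheta^{-4}\jb\eta^{-6}\|_2\lesssim
\big\|x^{5/2}\varsigma(x)^{-1}(1+x)^{-4}\big\|_{L^2(0,\infty)}+\ell^{-1}\lesssim1,
\end{equation}
where $x=\ell|\eta|$. The other terms are smaller:
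\begin{itemize}
\item $v\,\partial_yw_3$, $v\,g$ and the transport by the mean $u_3$ are
$O(1/\ell)$, because $|\eta|/\vartheta$ and $h/\vartheta$ are bounded near $0$;
\item $v\,\partial_yw_2$ is negligible, because $w_2=\la v[w]$;
\item all remaining terms are $O(\e^2\ell^3)=O(\e)$, because
$\vartheta^{-4}\le\ell^4$.
\end{itemize}

\smallskip\noindent\textbf{Step 3 (outputs in $\I$ with $n=0$).}
If $n_1=-n_2\ne0$ we use the divergence form
\[
\hat F=-i\big(\eta\,\hat v*\hat w+\e k\,\hat u_3*\hat w\big).
\]
By \eqref{eq:mean}, for $0<|k|\le6M$,
\[
|\widehat{\Lop^{-1}F}|\lesssim\e^{-C}\jb\eta^{-2}|\hat F|,\qquad
|\hat v[\Lop^{-1}F]|\lesssim\e^{-C}\jb\eta^{-3}|\hat F| .
\]
Hence every interaction other than $B_0$ produces a residual part of size
$\e^{-C}\la^2$. In $B_0$, every product containing a remainder from
Lemma~\ref{lem:I}(iii) produces a residual part of size $\e^{-C}\la^{1+1/9}$.
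Both sizes are negligible compared with $\la^{21/20}$.

The products of the parts marked $\flat$ give $F_2=0$ and
\[
|\hat F_3|+\e^{-1}|\hat F_1|\lesssim\e s_1^2(|\eta|+\e^2),
\]
with the weight $\w$ and any power of $\jb{k,\eta}$. Their total variation is
$O(\e^{-C}s_1^2)$. Solving \eqref{eq:L} with $n=0$, we get, with the same
weights,
\[
|\hat u_1|\lesssim\e^2s_1^2\frac{(|\eta|+\e^2)|\xi|}{|\xi|^6+\e^2},\qquad
|m|\lesssim\e s_1^2\frac{(|\eta|+\e^2)(|\xi|^4+\e^2|\xi|)}{|\xi|^6+\e^2}.
\]
Since $\e^2=\ell^{-6}$, these bounds imply \eqref{eq:princ}.

For $k=0$ the same splitting applies directly to $\hat g=\hat v*\hat w_1$.
Finally $\|g\|_{L^1(\dd y)}\lesssim\|\hat v\|_2\|\hat w_1\|_2$. At level one,
Lemma~\ref{lem:I} gives
$\|\hat v\|_2^2\le\|\hat v\|_1\|\hat v\|_\infty\lesssim s_1^2/\la$. For the other
modes use $\|\hat v\|_2=\|\hat u_2\|_2/\la$. In all cases
$\|g\|_{L^1(\dd y)}\lesssim\e^{-C}\la^{1/2}$.

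\smallskip\noindent\textbf{Step 4 (outputs in $\II$).}
We show that every interaction is $o(1)$ in the third sum of $\|\cdot\|_X$. Call
$u^\hi$ the factor with the larger $|k|$ and $u^\lo$ the other. Then
$|k_\hi|\ge M/2$, so $\varpi(k_\hi)=\la^{-10}\ge\varpi(k)$. Thus
\eqref{eq:tame} holds for the weight $r^{-|k|/M}\w$, with an additional factor
$1/\varpi(k_\lo)$.

Every mode with $k\ne0$ satisfies
$r^{-|k|/M}\|\jb\xi\w\hat u\|_2\lesssim\e^{-C}$. If $|k_\lo|\ge M/2$, the factor
$\la^{10}$ and \eqref{eq:crude} make the interaction negligible. Otherwise
$r^{-|k_\lo|/M}\le\varpi(k_\lo)$, and $u^\lo$ is measured with the weight $\w$
alone. The following cases are then negligible, by Step 1 and \eqref{eq:plain}:
\begin{itemize}
\item $u^\lo$ is a residual part, or is the mode $(0,0)$ acting by transport;
\item $u^\hi\notin\II$, since then $r^{-|k_\hi|/M}$ is compensated by the size of
$u^\hi$, while $u^\lo$ has size at most $s_1$;
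\item $u^\hi\in\II$, and the term is not one of
\[
F'=v[u^\hi]\,\partial_yu^\lo,\qquad F''=\la^{-1}u_3^\lo\,\partial_zu^\hi .
\]
\end{itemize}
To treat $F'$ and $F''$, normalize $\|u^\hi\|_\II=1$. Note that
$\rho_\hi\simeq\e|k|$ and $\kappa_\hi\ge\la/\e$. Hence
\[
\|\Pi\w\hat u^\hi\|_2\le\e^{-1},\qquad
\|\Pi\jb\xi\w\hat v[u^\hi]\|_{L^1+L^2}+\|\w\hat v[u^\hi]\|_1
\lesssim\e|k|(\e/\la)^{1/2}.
\]
On the part of $u^\lo$ where $\jb{n_\lo,k_\lo,\eta_\lo}\ge\jb{n_\hi,k_\hi}$,
\eqref{eq:tame} gains a factor $|k_\hi|^{-8}$. Since $|k_\hi|\ge M$ and
$s_1\la^{-1/2}\le\e^{-1}$, this part is $o(1)$ by \eqref{eq:plain}.

On the other part, the spare powers in \eqref{eq:tame} fall on $u^\lo$. By
Lemma~\ref{lem:I}(ii) and the definition of the principal parts, $\hat u_3^\lo$
and $\eta\hat u^\lo$ have $L^1$ norm, $L^2$ norm and total variation $O(\e s_1)$.
We let $\partial_\eta$ fall on these factors. For $F'$, \eqref{eq:disp} gives
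\[
\|\Lop^{-1}F'\|_\II\lesssim\e s_1(\e/\la)^{1/2}=(\e/\ell)^{1/2}.
\]
For $F''$ we have
\[
\|\Pi\w\hat F''\|_2+\|\Pi\w\partial_\eta\hat F''\|_2\lesssim\e|k|s_1 .
\]
Split $F''$ by smooth cutoffs at $|\xi|\simeq\la^{-1/8}$ and
$|\xi|\simeq\la^{-1/2}$. The lowest piece is negligible by \eqref{eq:disp}. For
the middle piece use \eqref{eq:disp} with its factor $\e$. For the highest piece
use \eqref{eq:plain} with its factor $\e$, together with
$\e|k|/\Pi\le1/(\la|\xi|)$. Both are bounded by
$C\e s_1\la^{-1/2}=C\ell^{-1/2}$.
\end{proof}

\subsection{Reduction to the amplitudes}

Let $Z$ be the space of real sequences $A_{n,k}$, with $n\ge1$ and
$k\equiv n\pmod2$, that are even in $k$ and satisfy
\[
\|A\|_Z=\sum\jb{n,k}^{12}\jb{k/n}^4e^{2n+20\gamma|k|}|A_{n,k}|<\infty .
\]
Write $A_n(z)=\sum_kA_{n,k}e^{ikz}$. Multiplication by
$n^{-1}\Lambda^{-D^2/n^2}$ turns \eqref{eq:amp} into an equation
$A=\mathscr F(A)$, where $\mathscr F$ is a continuous polynomial map on $Z$. Let
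$P_N$ be the truncation to $n,|k|\le N$. Define $\mathscr P_N:X\to P_NZ$ by
\[
(\mathscr P_Nu)_{n,k}=\frac1{is_n}\int_{|\eta|\le\eta_0}\hat v(n,k,\eta)\dd\eta .
\]
For $A\in P_NZ$ let $\mathscr E(A)=\Lop^{-1}(F^{(1)}+F^{(2)})$. For $n>0$ the
two forces vanish on $\eta\le0$. On $\eta>0$ they are
\begin{align*}
\hat F^{(1)}&=\frac i2s_ns_1^2\e^2(1-f)^2\sum_{k_1+k_2=k}A_{n,k_1}(A_1^2)_{k_2}
\frac{k_2^2\eta^3e^{-\eta^3/3}}{\eta^6+\R\e^2k_2^2}\;e_1,\\
\hat F^{(2)}&=i\delta_{n1}s_1s_2\e(1-f)\,\eta e^{-\eta^3/3}
\sum_{k_1+k_2=k}A_{2,k_1}A_{1,k_2}\,k_2\,\big(\e(1-f)k_2,\,0,\,1\big).
\end{align*}
Finally put $\Phi(u)=B_1(u,B_0(u,u))+B_2(u,u)$. This map involves only modes with
$n\ne0$.

\begin{proposition}\label{prop:red}
For each $N$ and all sufficiently small $\e$, the maps $\mathscr P_N$ and
$\mathscr E$ are bounded independently of $N$. In $C^2$ on bounded sets,
\[
\lim_{N\to\infty}\limsup_{\e\to0}\|\Phi-\mathscr E\circ\mathscr P_N\|=0,\qquad
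\lim_{\e\to0}\mathscr P_N\circ\mathscr E=P_N\mathscr F\quad\text{on }P_NZ .
\]
\end{proposition}

\begin{proof}
The bound for $\mathscr P_N$ follows from $|u|_\circ\lesssim\tau_n+\Xi$. The
bound for $\mathscr E$ follows from \eqref{eq:B1} and $Gs_2=1$; the factor
$\jb{k/n}^4$ in the norm of $Z$ absorbs the powers of $k_2$.

All the maps are sums of multilinear maps, so we may work mode by mode. Up to
$o(1)$, the proof of Proposition~\ref{prop:bil} bounds $B_1$ and $B_2$ through
$|\cdot|_\circ$, and the principal part of $B_0$ through $\Xi$. Inputs with
$n>N$ or $|k|>N$ are therefore uniformly small as $N\to\infty$. For the finitely
many other inputs we apply Lemma~\ref{lem:fixed}, with $\phi=is_nA_{n,k}$. The
mode $(-1,k)$ has mass $-is_1A_{1,k}$, and its profile is
\[
\hat u=i\e(1-f)k\,s_1A_{1,k}\,e^{-\eta^3/3}1_{\eta>0}\,\big(\e(1-f)k,\,0,\,1\big).
\]

In $B_2$ the horizontal transport terms are $O(\e^2)$. In the other terms we
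replace the differentiated factor by its profile. We may then replace $\hat v$
by a point mass at $0$, since $\eta$ times the profile is Lipschitz. The product
of $v$ at $n=-1$ with the profile at $n=2$ is supported in $\eta\le0$. There
$\omega^*=\tau_1^{-1}\ll G$, so it is negligible. The remaining product is
$F^{(2)}$.

In $B_0$, for $\eta=x/\ell$ with fixed $x>0$, symmetrization in $k_1,k_2$ gives
\[
\hat F_3=\tfrac i2\e s_1^2\,\eta\,\big((1-f)k(A_1^2)_k+o(1)\big).
\]
By \eqref{eq:mean}, the principal part satisfies
\[
\hat u_1=\frac i2\e^2s_1^2\,
\frac{\big((1-f)^2k^2(A_1^2)_k+o(1)\big)\eta^2}{\eta^6+\R\e^2k^2}.
\]
The bound \eqref{eq:B1} permits dominated convergence in $x$. Shifts of size
$\eta_0$ do not affect this profile, so $\hat v$ may again be replaced by a point
mass. The part $\eta\le0$ of the force is negligible. Hence $B_1$ produces
$F^{(1)}$, which proves the first limit.

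For the second limit insert the two forces in \eqref{eq:gain}. For them
$F_m+fbF_t$ equals $\hat F_1+(1-f)b\hat F_3$ to leading order. We use
\[
\int_0^\infty\frac{\eta^4\dd\eta}{\eta^6+\R\e^2k^2}=\frac\pi3\,\ell\,(\R k^2)^{-1/6},
\qquad\int_0^\infty\eta^2e^{-2\eta^3/3}\dd\eta=\frac12 .
\]
Since $G\ell s_1^2=Gs_2=1$, the result is $n^{-1}\Lambda^{-k^2/n^2}$ times
\[
-c_1\sum_{k_1+k_2=k}|k_2|^{5/3}(A_1^2)_{k_2}A_{n,k_1}
-\delta_{n1}c_2\sum_{k_1+k_2=k}k_2(2k_2+k_1)A_{2,k_1}A_{1,k_2}.
\]
This is $\mathscr F(A)_{n,k}$.
\end{proof}

\section{The amplitude equations}\label{sec:amp}

\begin{proposition}\label{prop:amp}
There is $\Lambda>1$ for which $\mathscr F$ has a fixed point $A^*\in Z$ such that
$A_1^*\ne0$ and $I-\mathscr F'(A^*)$ is invertible. Moreover
$P_N\mathscr F'(A^*)P_N\to\mathscr F'(A^*)$ in norm.
\end{proposition}

\begin{proof}
By rescaling $A_1$ and $A_2$ we may assume $c_1=c_2=1$. Take $A_n=0$ for $n\ge3$.
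Put $\mu=\Lambda^{-1/2}$ and $W=|D|^{5/3}A_1^2$.

\smallskip\noindent\textbf{Step 1 (the first two levels).}
We seek
\[
A_1=\big(2^{1/3}p_1/\mu\big)^{1/2}(\cos z+\mu^2\tilde A_1),\qquad
A_2=\mu^{-2}p_3\,(1+\mu p_2\cos2z+\mu^2\tilde A_2).
\]
Here $\tilde A_1$ has odd frequencies $|k|\ge3$, $\tilde A_2$ has even frequencies
$|k|\ge4$, and both lie in $\ell^1(\jb k^2)$. Then
$W=\mu^{-1}p_1(2\cos2z+O(\mu^2))$. After division by nonzero factors, the modes
$(n,k)=(2,0),(2,2),(1,1)$ of \eqref{eq:amp} read
\[
2+p_1p_2=O(\mu),\qquad p_1+p_2=O(\mu),\qquad1+2p_3=O(\mu).
\]
On the other modes we invert $\Lambda^{D^2/n^2}$. This gives
$\tilde A_1=O(\mu^{14})$ and $\tilde A_2=O(\mu^5)$. All right sides are analytic in
$\mu$ and in the unknowns.

At $\mu=0$ there is the solution $(p_1,p_2,p_3)=(\sqrt2,-\sqrt2,-\frac12)$,
$\tilde A_1=\tilde A_2=0$, and its Jacobian is invertible. The implicit function
theorem gives an analytic family of nondegenerate solutions for $0<\mu<\mu_0$,
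with
\[
W=\mu^{-1}p_1(\mu)\big(2\cos2z+O(\mu^{16})\big),\qquad p_1(0)=\sqrt2 .
\]

\smallskip\noindent\textbf{Step 2 (a fixed level $n\ge3$).}
The linearization at level $n$ is decoupled from the other levels. It is
$H_n=n\Lambda^{D^2/n^2}+W$, acting on even functions with $k\equiv n\pmod2$. We
show that $H_n$ is invertible on $L^2$ when $\mu$ is small, depending on $n$.
Write
\[
\frac\mu{p_1}H_n=\operatorname{diag}(d_k)+2\cos2z+O(\mu^{16}),\qquad
d_k=\frac n{p_1}\mu^{1-2k^2/n^2}.
\]
Let $K\ge1$ be the largest admissible $k$ with $2k^2<n^2$. As $\mu\to0$, we have
$d_k\to0$ for $|k|\le K$ and $d_k\to\infty$ for $|k|\ge K+2$. Eliminate the
frequencies $|k|\ge K+2$. The Schur complement is
\[
T_K+\operatorname{diag}(d_k)-(1+o(1))\,d_{K+2}^{-1}\,Q_K+O(\mu^{16}).
\]
Here $T_K$ is the compression of $2\cos2z$ to $|k|\le K$, and $Q_K$ is the
projection on $\cos Kz$.

A vector in the kernel of $T_K$ satisfies $x_{k+2}+x_{k-2}=0$ and
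$x_{\pm(K+2)}=0$. A nonzero even solution exists only if $4\mid K$. If there is
none, we are done. Otherwise the kernel is a line, on which $x_K\ne0$. On this
line the perturbation, including its second order terms, equals a positive
constant times
\[
d_K-d_{K+2}^{-1}+o\big(d_K+d_{K+2}^{-1}\big).
\]
We used $d_K\gtrsim\mu$ and $d_k=o(d_K)$ for $|k|<K$. The product $d_Kd_{K+2}$
tends to $0$, to $\infty$, or to $n^2/2\ne1$. So this expression is nonzero, and
$H_n$ is invertible.

\smallskip\noindent\textbf{Step 3 (choice of $\mu$).}
The operator $n^{-1}\Lambda^{-D^2/n^2}W$ is compact and analytic in
$\mu\in(0,\mu_0)$. The analytic Fredholm theorem \cite[Theorem VI.14]{RS} states
that if $T(\mu)$ is such a family and $I+T(\mu)$ is invertible at one point, then
it is invertible outside a discrete set. Choose $\mu$ outside the countable union
of these sets over $n\ge3$.

The Fourier coefficients of $A^*$ have Gaussian decay, by \eqref{eq:amp}. Hence
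$A^*\in Z$. On $Z$, the derivative $\mathscr F'(A^*)$ is compact on each level,
and its norm on level $n\ge3$ is $O(1/n)$. The Gaussian factor also shows that
the truncations converge in norm. Steps 1 and 2 show that $I-\mathscr F'(A^*)$
is injective, so it is invertible.
\end{proof}

\section{The steady states}\label{sec:proof}

\subsection{The whole space}

\begin{proof}[Proof of Theorem~\ref{thm:space}]
Split $u=u_{\ne}+u_0$ according to $n\ne0$ or $n=0$. By
Proposition~\ref{prop:bil}, equation \eqref{eq:fixed} reads
\[
u_0=B_0(u_{\ne},u_{\ne})+o(1),\qquad
u_{\ne}=B_1(u_{\ne},u_0)+B_2(u_{\ne},u_{\ne})+o(1).
\]
The errors are small in $C^2$ on bounded sets. Substitute the first equation in
$B_1$. This gives the equivalent system
\[
u_0=B_0(u_{\ne},u_{\ne})+o(1),\qquad u_{\ne}=\Phi(u_{\ne})+o(1),
\]
whose principal part is triangular.

Take $u_{\ne}^0=\mathscr E(P_NA^*)$ and $u_0^0=B_0(u^0_{\ne},u^0_{\ne})$. By
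Propositions~\ref{prop:red} and \ref{prop:amp}, $\mathscr P_Nu^0$ is close to
$A^*$. The error in the system is then as small as we wish, if first $N$ is
large and then $\e$ is small. The identity
\[
(I-\mathscr E'\mathscr P_N)^{-1}
=I+\mathscr E'(I-\mathscr P_N\mathscr E')^{-1}\mathscr P_N
\]
shows that the linearization at $u^0$ has an inverse bounded independently of
these choices. The second derivatives are bounded as well. The contraction
principle gives a solution $u^*$ near $u^0$. It is nonzero, because
$\mathscr P_Nu^*$ is close to $A^*$. We record that
\begin{equation}\label{eq:nondeg}
\varphi\mapsto\varphi-\mathscr T(u^*,\varphi)-\mathscr T(\varphi,u^*)
\quad\text{is invertible on }X .
\end{equation}

The norm of $X$ shows that $u^*$ is bounded, that
$\|\nabla u^*\|_{L^\infty}\lesssim\e^{-C}\la^{1/2}$, and that
$u^*-\overline{u^*}$ belongs to $H^{12}$ on a period cell. The mean flow has
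$g\in L^1\cap L^2$. The solution is smooth by elliptic regularity. Multiplying the
equation by $u^*$ gives the energy identity of the theorem. Finally, the scaling
$u\mapsto Lu(\cdot/L)$, $\nu\mapsto L^2\nu$ preserves \eqref{eq:pert} and
$\|\nabla u\|_{L^\infty}$. This yields every $\nu>0$.
\end{proof}

\subsection{The channel}

\begin{proof}[Proof of Theorem~\ref{thm:channel}]
Fix $\e$ and $u^*$ as above, and put $w^*=u^*-\overline{u^*}$. We solve the
problem with viscosity $\la$ in $|y|<H$, for all large $H$. Rescaling by $H$ then
gives viscosity $\nu=\la/H^2$ in $|y|<1$.

\smallskip\noindent\textbf{Step 1 (an approximate solution).}
Let $\mathcal V_H$ be the space of divergence-free $H_0^1$ fields in $|y|<H$ with
our periods and symmetries and with zero horizontal mean. For
$w\in\mathcal V_H$, the mean flow that vanishes at the walls is
\[
U_H[w](y)=\frac1\la\Big(\int_0^y\overline{w_1w_2}\dd y'
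-\frac yH\int_0^H\overline{w_1w_2}\dd y'\Big).
\]
For $H=\infty$ we omit the second term. We must solve $\mathscr G_H(w)=0$ in
$\mathcal V_H'$, where
\[
\mathscr G_H(w)=-\la\Delta w+(y+U_H)\partial_xw
+(1-f+U_H')w_2e_1+fw_1e_2+w\cdot\nabla w .
\]
The second derivative of $\mathscr G_H$ is bounded on bounded sets, uniformly in
$H$. This follows from the embeddings $H^1\subset L^4$ and
$H^1\subset L_y^\infty L^2_{x,z}$.

Let $\chi$ be an even cutoff supported in $(-1,1)$ and equal to $1$ near $0$.
With $\nabla_h=(\partial_x,0,\partial_z)$, set
\[
w_H=\chi(y/H)w^*-H^{-1}\chi'(y/H)\nabla_h\Delta_h^{-1}w_2^*\in\mathcal V_H .
\]
The fluctuating part of the pressure is square integrable, $|y|/H\le1$, and
$U_H[w_H]$ converges boundedly and locally uniformly to $\overline{u_1^*}$. Hence
$\mathscr G_H(w_H)\to0$ in $\mathcal V_H'$.

\smallskip\noindent\textbf{Step 2 (uniform invertibility).}
The operator $L_H=\mathscr G_H'(w_H)$ is Fredholm of index zero. Suppose its
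inverse is not uniformly bounded. Then, along a sequence $H\to\infty$, there are
$\psi_H$ of unit $H^1$ norm with $L_H^*\psi_H\to0$. A weak limit $\psi$ satisfies
$\jb{L_\infty\varphi,\psi}=0$ for all compactly supported
$\varphi\in\mathcal V_\infty$. By the same cutoff as in Step 1, this extends to
all $\varphi\in\mathcal V_\infty$ with $y\partial_x\varphi\in L^2$.

Let $F$ be a force with zero horizontal mean, finitely many modes and
$\hat F\in C_c^\infty$. Then $\Lop^{-1}F\in X$. By \eqref{eq:nondeg}, the equation
$L_\infty\varphi=F$ has a solution $\varphi\in\mathcal V_\infty$, and the equation
itself shows that $y\partial_x\varphi\in L^2$. Such forces are dense, so $\psi=0$.

Thus $\psi_H\to0$ locally in $L^2$. Since $w^*$ and $\nabla w^*$ decay as
$|y|\to\infty$, all terms of $L_H^*\psi_H$ that contain $w_H$ or $U_H'$ tend to
zero. Dropping the index $H$ from $\psi_H$, we are left with
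\[
-\la\Delta\psi-(y+U_H)\partial_x\psi+f\psi_2e_1+(1-f)\psi_1e_2=o(1)
\quad\text{in }\mathcal V_H' .
\]
Test the $x$-independent part with $(\frac{f-1}f\psi_1,\psi_2,\psi_3)$. The cross
terms cancel and $\frac{f-1}f>0$, so this part tends to zero in $H^1$. Test the
remaining part $\tilde\psi$ with the divergence-free field
\[
\tanh y\;\partial_x^{-1}\tilde\psi
-\operatorname{sech}^2y\;\partial_x^{-2}\tilde\psi_2\,e_1 .
\]
As $U_H$ is bounded, we obtain $\int|y||\tilde\psi|^2\le C$. Hence
$\tilde\psi\to0$ in $L^2$. Testing with $\tilde\psi$ then gives
$\nabla\tilde\psi\to0$ in $L^2$. This contradicts $\|\psi_H\|_{H^1}=1$.

\smallskip\noindent\textbf{Step 3 (conclusion).}
The contraction principle gives a solution $w$ with $\|w-w_H\|_{H^1}\to0$. Then
$u=w+U_H[w]e_1$ is a smooth steady solution with no-slip boundary values. Its mean
flow is bounded, and $\mathcal D(u)\to\mathcal D(u^*)>0$. Rescaling gives the
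periods and the two estimates of the theorem.

In the rescaled channel, the mean stress
$\nu(1+\partial_y\bar u_1)-\overline{u_1u_2}$ is independent of $y$. Integrate it
over $(-1,1)$ and use $-\int\overline{u_1u_2}\dd y=\nu\mathcal D(u)$. This gives
the value $\nu(1+\frac12\mathcal D(u))$.
\end{proof}

\appendix
\section{A technical lemma}

\begin{lemma}\label{lem:osc}
Let $J\ge0$, $0\le\beta\le1$ and $\int(1-\beta)\dd s\le1$. Suppose
$x_{ss}+\beta x_s+Jx=0$, and let $s\ge s'$.
\begin{enumerate}
\item[\rm(i)] The quantity $E=|x|+|x_s|/(1+\sqrt J)$ satisfies
$E(s)\le Ce^{-j(s-s')}E(s')$, where $j=\frac12\min(J,1)$ and $C$ is absolute.
\item[\rm(ii)] If $|x_s(s')|\le\delta|x(s')|$, and $\delta$ and $J$ are small, then
\[
x(s)=x(s')\exp\big(-J(s-s')+O(\delta+J+J^2(s-s'))\big).
\]
\end{enumerate}
\end{lemma}

\begin{proof}
For $\beta=1$ the characteristic roots are $-\frac12\pm(\frac14-J)^{1/2}$. Their
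real parts are at most $-\min(J,\frac12)$. Near the double root $J=\frac14$ this is
strictly less than $-j$. So (i) holds uniformly for $\beta=1$. The term
$(1-\beta)x_s$ is a perturbation of integrable norm, and Gronwall's inequality
gives (i) in general.

For (ii), the function $\zeta=x_s/x+J$ solves
\[
\zeta_s=-\beta\zeta-(1-\beta)J-(\zeta-J)^2 .
\]
Since $\exp(-\int_{s'}^s\beta)\le e^{1-(s-s')}$, a continuity argument gives
$|\zeta|\lesssim\delta+J$. Duhamel's formula then gives
$\int_{s'}^s|\zeta|\lesssim\delta+J+J^2(s-s')$.
\end{proof}

\end{document}
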